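\documentclass[a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\val}{\mathsf{val}}
\newcommand{\mk}{\mathsf{mark}}
\newcommand{\enc}{\mathsf{enc}}
\newcommand{\code}{\mathsf{code}}
\newcommand{\head}{\mathsf{head}}
\newcommand{\tail}{\mathsf{tail}}
\newcommand{\wake}{\mathsf{wake}}
\newcommand{\Zip}{\mathsf{Zip}}
\newcommand{\Right}{\mathsf{Right}}
\newcommand{\Left}{\mathsf{Left}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Os}{O^{*}}

\title{Pattern Matching and Equality Testing \\ on Fully Compressed Strings in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
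A straight-line program is a context-free grammar that derives a single string, whose length can be exponential
in the size of the grammar. Ganardi and Gawrychowski showed that an explicit pattern can be found in such a string
in linear time. When the pattern is compressed as well, the best published bound is Je\.z's $O((n+m)\log M)$,
where $n$ and $m$ are the sizes of the two grammars and $M\le 2^m$ is the length of the pattern.
This is quadratic in the input size. Even for testing whether two grammars derive the same string,
no truly subquadratic algorithm was known on a machine with words of logarithmic size.
We give near-linear algorithms for both problems. Fully compressed pattern matching can be solved deterministically
in $O((n+m)\log^9(n+m))$ time if lengths can be added and compared in constant time.
Equality can be tested in $O(n\log^9 n)$ time, with high probability, using only $O(\log n)$-bit words.
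Both algorithms simulate a locally consistent parsing in which a rule takes part, on average,
in only $O(\log^* n)$ of the up to $n$ rounds.
\end{abstract}

\section{Introduction}

Two of the first questions one can ask about strings $p$ and $t$ are whether they are equal and whether $p$ occurs in $t$.
For explicit strings both take linear time~\cite{KMP77}. Repetitive strings, however, have much shorter descriptions,
and one would like the running time to depend only on the size of the description.
The usual model is the \emph{straight-line program} (SLP), a context-free grammar that derives exactly one string.
An SLP of size $n$ can derive a string of length $N=2^{\Theta(n)}$. Such lengths arise when SLPs are used inside other
algorithms, for example for bisimilarity~\cite{HJM96} or for word problems in groups~\cite{Sch08}.
A factor of $\log N$ in the running time is then a factor of $n$.

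Equality of SLP-compressed strings was shown to be decidable in polynomial time in 1994, independently by
Hirshfeld, Jerrum and Moller~\cite{HJM96}, by Mehlhorn, Sundar and Uhrig~\cite{MSU97}, and by Plandowski~\cite{Pla94}.
In the more general \emph{fully compressed pattern matching} problem we are given SLPs of sizes $n$ and $m$
for a text and for a pattern of length $M$. The first polynomial algorithm~\cite{KRS95} was improved to
$O(n^2m^2)$ time~\cite{MST97}, to $O(n^2m)$~\cite{Lif07}, and finally by Je\.z~\cite{Jez15} to $O((n+m)\log M)$,
assuming that $M$ fits in a machine word. Je\.z's algorithm is also the fastest known deterministic equality test.
Karp--Rabin fingerprints~\cite{KR87} test equality with $O(n)$ arithmetic operations, but their analysis requires
numbers of $\Theta(\log N)$ bits, so that on short words they too need quadratic time.

Ganardi and Gawrychowski~\cite{GG22} removed the dependence on the length when only the text is compressed:
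an explicit pattern of length $m$ is found in $O(n+m)$ time on a word RAM whose words can hold $N$.
Their algorithm relies on the suffix tree of the pattern, which cannot be built if the pattern is exponentially long.
This leaves the question of whether the fully compressed problems really need quadratic time.

\paragraph{Our results.}
We show that they do not. The first theorem holds in the model of~\cite{GG22}, where a word can hold the lengths of the strings.

\begin{theorem}\label{thm:pm}
Given SLPs of sizes $n$ and $m$ for a text $t$ and a pattern $p$, one can decide deterministically in
$O((n+m)\log^9(n+m))$ time whether $p$ occurs in $t$. Numbers of more than $O(\log(n+m))$ bits are only added and compared.
\end{theorem}

The second theorem needs no long words. The algorithms in it err with probability at most $n^{-c}$, for any fixed $c$.

\begin{theorem}\label{thm:eq}
On a randomized RAM with $O(\log n)$-bit words:
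\begin{enumerate}[(a)]
\item The nonterminals of an SLP of size $n$ can be partitioned according to the strings they derive in $O(n\log^9 n)$ time.
In particular, two SLPs can be tested for equality in near-linear time.
\item Fully compressed pattern matching on SLPs of total size $n$ takes $O(n\log^9 n\cdot\log(\rho+1))$ time,
where $\rho$ is the largest integer such that the pattern contains $u^\rho$ for a nonempty string $u$.
\end{enumerate}
\end{theorem}

For $p=a^M$ and $t=a^N$, pattern matching asks to compare two numbers given by addition circuits. We do not know how to do
this in subquadratic time on short words, and this is the only source of the factor $\log(\rho+1)$.
We have not optimized the exponent 9. The algorithms of~\cite{GG22,Jez15} remain faster for explicit or mildly compressed patterns.

\paragraph{Techniques and comparison with prior work.}
Like~\cite{MSU97,ABR00,Jez15}, we shorten all strings by a sequence of rounds of locally consistent parsing.
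For a rule $A\to BC$, the parse of $A$ consists of the parses of $B$ and $C$ with a few letters between them, which we call
the \emph{seam}. Earlier algorithms update every seam in every round. There can be $\Theta(n)$ rounds, so we cannot afford even to
list these letters.

Instead, a rule \emph{sleeps} as long as the parses of both $B$ and $C$ are long. Only letters of awake rules
may influence the parsing. All other letters just absorb their neighbours. The parsing cuts a string into
\emph{return words}~\cite{Dur98} of overlapping windows, which are selected by deterministic coin tossing~\cite{CV86} and
play the role of a synchronizing set~\cite{KK19}. One adaptive bit per round, in the spirit of Je\.z's greedy choice of pairs,
keeps the total work on awake rules near-linear.

When a rule wakes up, we must recover its seam after all the rounds it has missed. We do this by a memoized recursion over dyadic
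intervals of rounds, as in Gosper's simulation of cellular automata~\cite{Gos84}. If the seam contains a letter that is
ignored by the parsing throughout an interval, then its two sides evolve independently, and this case is easy.
Otherwise the seam belongs to a small dictionary. The main new argument is that such seams share almost all of their subproblems.
We prove this with a heavy path decomposition~\cite{ST83} of a trie of exponentially long strings, which appears only in the analysis.

\paragraph{Organisation of the paper.}
Section~\ref{sec:prelim} introduces the tools and the parsing. Section~\ref{sec:main} derives both theorems from a bound on
the cost of recovering seams, Proposition~\ref{prop:seam}. The algorithm behind that bound is given in Section~\ref{sec:seam},
and its analysis is completed in Section~\ref{sec:count}.

\paragraph{Related work.}
Lohrey surveys algorithms on SLPs~\cite{Loh12} and equality testing in particular~\cite{Loh15}.
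Fingerprints for compressed strings are studied in~\cite{GKPR96,SS12}, and K\"onig and Lohrey~\cite{KL15} place equality
testing in $\mathsf{coRNC}^2$. Dynamic strings support concatenation, splitting and equality tests in time logarithmic in their
length~\cite{GKKLS18}. Several neighbouring problems are hard for two SLPs, including Hamming distance~\cite{Lif07}
and subsequence testing~\cite{Loh26}.

\section{Preliminaries}\label{sec:prelim}

From now on all input strings are derived by nonterminals of a single SLP of size $n$, and $n$ exceeds a suitable constant.
Its rules have the form $A\to a$ or $A\to BC$, where $B$ and $C$ are called the \emph{children} of $A$.
We identify a nonterminal with its rule. The string derived by $A$ is $\val(A)$, and $1\le|\val(A)|\le 2^n$.
The notation $\Os(\cdot)$ hides powers of $\log^* n$.

A \emph{run} of a string is a maximal substring $x^e$, where $x$ is a letter, and $e$ is its \emph{exponent}.
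Strings with few runs are stored as lists of runs. Until Section~\ref{sec:short}, exponents are added and compared in constant time.

An interval of integers is \emph{dyadic} if it has the form $[k2^i,(k+1)2^i)$. For $a\ge1$, let $a^+$ be $a$ plus the largest power
of two dividing $a$, and let $0^+=\infty$. A dyadic interval $[a,b)$ satisfies $b\le a^+$, and $a<j<a^+$ implies $j^+\le a^+$.
The binary expansion of $j$ splits $[0,j)$ into dyadic intervals, whose left endpoints are exactly the numbers $a$ with $a<j<a^+$.

We use three classical results. The second is the local algorithm for a maximal independent set of a path.

\begin{lemma}[\cite{MSU97}]\label{lem:msu}
A collection of strings can be maintained deterministically under creating a one-symbol string, concatenating and splitting,
where the arguments are kept. Every string gets an $O(\log n)$-bit signature, and two signatures agree if and only if the strings do.
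If the lengths and the number of operations are $n^{O(1)}$, then each operation takes $\Os(\log^2 n)$ time.
\end{lemma}

\begin{lemma}[\cite{CV86,GPS88}]\label{lem:cv}
Call a string over $[1..n^2]$ \emph{proper} if adjacent letters differ. There are $\lambda$ with $5\le\lambda=O(\log^* n)$ and
a function $\mk$ from proper strings of length $\lambda$ to $\{0,1\}$, computable in $\Os(\log n)$ time, with the following property.
In any proper string, $\mk$ equals $1$ on at most one of any two, and on at least one of any three, consecutive substrings of length $\lambda$.
\end{lemma}

\begin{lemma}[\cite{ST83}]\label{lem:st}
A rooted forest on $n$ nodes labelled from a monoid can be maintained under linking, cutting, relabelling, and computing the product of
the labels from a node to its root, with $O(\log n)$ amortized steps and monoid operations per request.
\end{lemma}

\paragraph{The parsing.}
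Put
\[
\Lambda=\lambda+1,\qquad \mu=\Lambda+1,\qquad \kappa=2\Lambda .
\]
The letters of level $0$ are the terminals. For each level $j$ the algorithm will fix a bit $\beta_j$ and a set $K_j$ of
\emph{known} letters of level $j$, numbered by integers up to $n^2$.

A \emph{window} is a string with exactly $\Lambda$ runs, of which the first and the last have exponent $1$.
Suppose that the letters $c_1,\dots,c_\Lambda$ of its runs are known. Then the window has \emph{type} $\beta\in\{0,1\}$ if
$\mk(c_{1+\beta}\cdots c_{\lambda+\beta})=1$. No window has both types. A \emph{marker} of level $j$ is a window of known letters
that has type $\beta_j$.

The windows in a string correspond to its groups of $\Lambda$ consecutive runs, so both their starts and their ends strictly increase.
By Lemma~\ref{lem:cv}, two consecutive windows are never both markers, and any three consecutive windows of known letters include a marker.
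In particular,
\begin{equation}\label{eq:sparse}
\text{two markers never start at adjacent letters and never end at adjacent letters.}
\end{equation}
If $Z$ contains a marker, then $\head(Z)$ is its shortest prefix, and $\tail(Z)$ its shortest suffix, that contains one.

A \emph{return word} is a string with exactly two occurrences of markers, one a prefix and the other a suffix.
The letters of level $j+1$ are the return words of level $j$. For a string $Z$ of level $j$, let $f_j(Z)$ list the occurrences of
return words in $Z$ from left to right. The length of $f_j(Z)$ is at most half the number of runs of $Z$.
Consecutive letters of $f_j(Z)$ overlap in a marker. Gluing the letters of a nonempty substring $W$ of $f_j(Z)$ along these markers gives
a substring of $Z$, the \emph{expansion} of $W$. It depends only on $W$, and $f_j$ maps it back to $W$.

For a string $Z$ of level $a$, its \emph{image} at level $j\ge a$ is $f_{j-1}(\cdots f_a(Z))$. Expanding a substring of the image
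repeatedly gives its \emph{level-$a$ expansion}. The interval that this expansion occupies in $Z$ is the \emph{span} of the substring.

\begin{lemma}\label{lem:parse}
\leavevmode
\begin{enumerate}[(a)]
\item Along an image of $Z$, both endpoints of the spans of the letters strictly increase. The image of a substring $Y$ of $Z$ consists of exactly
those letters whose spans lie within $Y$.
\item If $|s|\le\mu$, then $f_j(YsZ)=f_j(Y)\,s'\,f_j(Z)$ with $|s'|\le\mu$.
\item If in (b) both $Y$ and $Z$ contain markers, then the expansion of $s'$ is $\tail(Y)\,s\,\head(Z)$, and $s$ lies within the span of one letter of $s'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Being a return word does not depend on the context, and no occurrence of a return word contains another. This gives (a) by induction on the level.

For (b), call a pair of adjacent distinct letters a change. A window consists of $\Lambda-1$ consecutive changes, and at most $|s|+1$ changes
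lie neither in $Y$ nor in $Z$. So the windows that lie neither in $Y$ nor in $Z$ form a consecutive group of at most $|s|+\Lambda-1\le2\Lambda$.
At most $\Lambda$ of them are markers, and hence $|s'|\le\Lambda+1$.

In (c), $s'$ lists the return words from the last marker of $Y$ to the first marker of $Z$. Take the last marker that starts at or before
the first letter of $s$. The next marker starts after this letter and has length at least $\Lambda\ge|s|-1$.
So the return word formed by the two markers covers $s$.
\end{proof}

\section{Reduction to seam queries}\label{sec:main}

Let $X_j$ be the image of $\val(X)$ at level $j$. It is empty for $j>n$. By Lemma~\ref{lem:parse}(b), each rule $A\to BC$ satisfies
\[
A_j=B_j\,s_j(A)\,C_j,\qquad |s_j(A)|\le\mu,\qquad s_0(A)=\varepsilon .
\]
The string $s_j(A)$ is the \emph{seam}. We use the following terms at level $j$.
\begin{itemize}
\item $X$ is \emph{long} if $X_j$ has more than $\kappa$ runs, and \emph{short} otherwise. A short nonterminal stays short at later levels,
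and a nonterminal with a long child is long.
\item The \emph{left end} of a long $X$ consists of the first $\kappa$ runs of $X_j$. The \emph{left history} of $X$ lists its left ends at the levels $0,1,\dots$
at which it is long, each end being treated as one symbol. Right ends and right histories are symmetric.
\item The \emph{explicit part} $e_j(A)$ is $A_j$ without the images of the long children of $A$. The \emph{neighbourhood} $N_j(A)$ is
$e_j(A)$ extended by the adjacent end of each long child.
\item $A$ is \emph{asleep} if it has two long children, and \emph{awake} otherwise. The first level at which it is awake is $\wake(A)$.
An awake rule is \emph{busy} if its explicit part is nonempty.
\end{itemize}
We let $K_j$ be the set of letters in the explicit parts of the busy rules. An explicit part has at most $2\kappa+\mu$ runs, so $|K_j|\le n^2$.
All terminals of the SLP are known. The bit $\beta_j$ is chosen in the proof of Proposition~\ref{prop:levels}.

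\begin{lemma}\label{lem:ends}
Let $X$ be long at level $j$. Each of its ends consists of known letters and contains two markers, so $X_{j+1}\neq\varepsilon$.
If $X$ is also long at level $j+1$, then $\head(X_j)$ and $\head(X_{j+1})$ determine its left end at level $j$. The same holds for tails and the right end.
\end{lemma}

\begin{proof}
If the left child of $X$ is long, it has the same left end as $X$. Otherwise $X$ is awake and its left end lies in $N_j(X)$.
By induction on the grammar, the end consists of known letters. It has $\Lambda+1\ge6$ windows, and thus two markers.
Gluing $\head(X_j)$ to the expansion of $\head(X_{j+1})$ gives a prefix of $X_j$ with at least $\Lambda+1$ markers.
This prefix has at least $3\Lambda>\kappa$ runs.
\end{proof}

If $A\to BC$ is asleep at level $j$, we write $u_j=\tail(B_j)$, $v_j=\head(C_j)$ and $s_j=s_j(A)$. Then
\begin{equation}\label{eq:step}
s_{j+1}=f_j(u_js_jv_j),\qquad\text{and the expansion of $s_{j+1}$ is $u_js_jv_j$.}
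\end{equation}

\paragraph{Representation of letters.}
For a string $Z$ of level $j$, we obtain $\enc(Z)$ by replacing every run $x^e$ of a known letter by a \emph{token} $(j,x,e)$,
and every occurrence of an unknown letter $x$ by $\code(x)$. Here $\code(x)=\langle\,\enc(x)\,\rangle$, where $x$ is read as a string of
level $j-1$ and $\langle$, $\rangle$ are two bracket symbols. Distinct letters of one level have distinct codes.

We store the code of each letter of positive level, and every history, using Lemma~\ref{lem:msu}.
Balanced search trees store the sets $K_j$ and name tokens and ends by integers in order of first appearance.
The codes have length $\Os(n)$. Indeed, each letter we create is either a return word of $O(\Lambda)$ known runs or arises from~\eqref{eq:step}.
In the latter case every unknown letter of $s_j$ lies in just one return word, because markers consist of known letters.
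So the total code length of a seam grows by $O(\Lambda^2)$ per level.

\medskip
Suppose that the levels below $j$ have been constructed and that $A$ is asleep at level $j-1$. A \emph{seam query} asks for $s_j(A)$,
given the histories of the children of $A$ up to level $j-1$. The following is proved in Sections~\ref{sec:seam} and~\ref{sec:count}.

\begin{proposition}\label{prop:seam}
Suppose that $s_{\wake(A)}(A)$ is queried whenever a sleeping rule $A$ wakes up. These queries, together with $O(n)$ further seam queries,
can be answered in total time $\Os(n\log^8 n)$.
\end{proposition}

\subsection{Constructing the levels}

For a dyadic interval $I$, let $\nu_I$ be the number of distinct restrictions to $I$ of left and right histories of nonterminals that are long throughout $I$.

\begin{proposition}\label{prop:levels}
The bits $\beta_j$ can be chosen so that the explicit parts of busy rules have $O(n\Lambda)$ runs in total over all levels, and
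$\sum_I\nu_I=\Os(n\log n)$. The neighbourhoods of busy rules and all histories can be computed in $\Os(n\log^3n)$ time,
plus one seam query for each rule that wakes up.
\end{proposition}

\begin{proof}
The explicit parts at level $0$ are computed bottom-up. Suppose that we have the neighbourhoods of the busy rules at level $j$.
For a busy $A$, consider the windows of $A_j$ that do not lie within a long child. They lie in $N_j(A)$, and their number is at most the
number of runs of $e_j(A)$, since $A$ has at most one long child. We choose $\beta_j$ so that at most half of all these windows, over all busy rules, have type $\beta_j$.

For each busy $A$ we compute $f_j(u\,e_j(A)\,v)$. Here $u$ is the tail of the left child if that child is long, $v$ is the head of the right child
if that child is long, and otherwise they are empty. The result is $e_{j+1}(A)$, unless a child turns short.
Its length is at most the number of markers among the windows considered for $A$. An empty explicit part of an awake rule stays empty until a child turns short.

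Next we find the nonterminals that turn short. We work bottom-up with a priority queue, starting from the busy rules. A nonterminal without long children is short
if and only if its explicit part has at most $\kappa$ runs. When it turns short, we add its image to the explicit part of every rule that uses it.
If such a rule was asleep, we first obtain its seam by a seam query.

Let $\Phi_j$ be the total number of runs in explicit parts of busy rules at level $j$, and let $c_j$ be the number of rules with a child that turns short at level $j$.
Then $\Phi_0=O(n\Lambda)$ and $\Phi_{j+1}\le\Phi_j/2+O(\Lambda c_{j+1})$. As $\sum_jc_j\le2n$, we get $\sum_j\Phi_j=O(n\Lambda)$.

It remains to maintain ends and histories. We describe the left ones. Arrange the long nonterminals in a forest.
The parent of $A\to BC$ is $B$ if $B$ is long, and it is $C$ if $B$ is short and $e_j(A)=\varepsilon$. In the remaining case $A$ is a root, and it is busy.
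A node has the same left end as its parent, and it changes its parent $O(1)$ times.

We label a root with its whole history, and any other node with its history before it got its current parent.
Let $y\triangleright z$ be $y$ followed by the symbols of $z$ after position $|y|$. This operation is associative,
and the history of a node is the $\triangleright$-product of the labels on the path to its root. So Lemmas~\ref{lem:msu} and~\ref{lem:st}
give any history, and hence any current end, in $\Os(\log^3n)$ amortized time.
At a new level we read the histories of the nodes that change their parent or turn short, and then update the forest.
Then we process the busy rules bottom-up, computing their neighbourhoods and extending the labels of the roots.
This takes $O(n\Lambda)$ forest operations in total.

Finally, let $X$ be long throughout $I$. In the forest at the first level of $I$, go up from $X$ to the first node that is busy or changes its parent during $I$.
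This node has the same history on $I$ as $X$. There are $O(n\Lambda)$ such events, and each lies in $O(\log n)$ dyadic intervals
of length $O(n)$. This bounds $\sum_I\nu_I$.
\end{proof}

\subsection{Equality}\label{sec:equal}

Describe a nonterminal $X$ by its two histories and by $X_r$, where $r$ is the first level at which $X$ is short.
The maps $f_j$ are common to all nonterminals, so the description depends only on $\val(X)$.
Conversely, for $j<r$ the string $X_j$ is obtained by gluing its head, the expansion of $X_{j+1}$, and its tail. So the description determines $\val(X)$.
Sorting the descriptions, with histories represented by signatures, partitions the nonterminals by their values.
By Propositions~\ref{prop:seam} and~\ref{prop:levels}, the total time is $\Os(n\log^8n)\subseteq O(n\log^9n)$.

\subsection{Pattern matching}\label{sec:pm}

Let $\val(P)=p$ and $\val(T)=p\#t\#p$, where $\#$ is a new terminal, and assume that all nonterminals are reachable from $T$.
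Let $r$ be the first level at which $P$ is short. Then $P_r\ne\varepsilon$ by Lemma~\ref{lem:ends}. For $j<r$ put $\pi_j=\head(P_j)$.

Every letter of level $0$ is \emph{left-good}. For $j<r$, a letter of level $j+1$ is left-good if, as a string of level $j$,
it ends with $x\pi_j$ for a left-good letter $x$. \emph{Right-good} letters are defined symmetrically using $\tail(P_j)$.

\begin{lemma}\label{lem:occ}
The pattern $p$ occurs in $t$ if and only if $T_r$ contains $xP_ry$ for a left-good letter $x$ and a right-good letter $y$.
\end{lemma}

\begin{proof}
An occurrence of $p$ in $t$ gives an occurrence of $P_j$ in $T_j$ for each $j\le r$. It is preceded by some letter $x_j$, because the first copy
of $p$ also has a nonempty image. The return word $x_{j+1}$ ends with the first marker of this occurrence of $P_j$.
It begins with an earlier marker, which must start before the occurrence. So $x_{j+1}$ ends with $x_j\pi_j$, and all $x_j$ are left-good. The right side is symmetric.

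Conversely, if $x$ is left-good and $y$ is right-good, then the expansion of $xP_{j+1}y$ contains $x'P_jy'$ with $x'$ left-good and $y'$ right-good.
At level $0$ we obtain an occurrence of $p$ in $p\#t\#p$ that is neither a prefix nor a suffix. It lies in $t$.
\end{proof}

\begin{lemma}\label{lem:good}
Let $1\le j\le r$, and suppose that we know which known letters of levels below $j$ are left-good.
Then we can test a letter $x$ of level $j$ for being left-good in $\Os(\log^3n)$ time.
\end{lemma}

\begin{proof}
For $i\le j$ let
\[
D_i=\enc(\pi_i)\,\rangle\;\enc(\pi_{i+1})\,\rangle\;\cdots\;\enc(\pi_{j-1})\,\rangle ,
\]
so that $D_j=\varepsilon$. These are substrings of one string, which we precompute.
The code of $x$ ends with $\rangle D_i$ if and only if there are unknown letters $x_{j-1},\dots,x_i$ such that, with $x_j=x$, each $x_{k+1}$ ends with $x_k\pi_k$.
By binary search we find the smallest $i\ge1$ for which this holds. Then $x$ is left-good if and only if $x_i$ is.

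By the choice of $i$, and since all letters of level $0$ are known, $x_i$ does not end with an unknown letter followed by $\pi_{i-1}$.
So $x_i$ is left-good if and only if it ends with a known left-good letter followed by $\pi_{i-1}$.
This can be read off the at most $\kappa+1$ tokens that directly precede $\rangle D_i$ in $\code(x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pm}]
We construct all levels, and then obtain $s_r(A)$ for each rule $A$ that is asleep at level $r$, by a seam query if $r>0$.
Now we have every explicit part $e_r(A)$. Using Lemma~\ref{lem:good} and its mirror image, we classify the known letters level by level, and then the letters of these seams.
These are $\Os(n)$ letters.

We compute bottom-up the first and the last $\kappa+3$ runs of each $X_r$, or all its runs if there are fewer.
A string $xP_ry$ has at most $\kappa+2$ runs. Consider the lowest node of the derivation tree whose image contains a given occurrence of it.
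This shows that $xP_ry$ occurs in $T_r$ if and only if it occurs in some $e_r(A)$ extended by the stored runs of the long children of $A$.
Each of these strings has $O(\Lambda)$ runs, so we test the condition of Lemma~\ref{lem:occ} on it directly.
The total time is $\Os(n\log^8n)$, where $n$ is the combined size of the grammars.
Here, and in Section~\ref{sec:seam}, the only long numbers are exponents, and they are only added and compared.
\end{proof}

\subsection{Short words}\label{sec:short}

\begin{proof}[Proof of Theorem~\ref{thm:eq}]
Outside Section~\ref{sec:pm}, the order of two exponents is used only to arrange search trees, and the names these trees assign do not depend on it.
All other decisions about exponents are equality tests. An exact execution involves $n^{O(1)}$ exponents, each at most $2^{O(n)}$.
Hence only $n^{O(1)}$ primes divide a nonzero difference of two of them. We store the exponents modulo a random prime of $O(\log n)$ bits.
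With probability at least $1-n^{-c}$ all equality tests have their true outcome. We stop if the time bound is exceeded. With Section~\ref{sec:equal} this proves (a).

Section~\ref{sec:pm} also tests whether an exponent is at least $e$, $e+1$ or $e+2$, where $e$ is the exponent of a run in $P_r$ or in the head or tail of some $P_j$.
The level-$0$ expansion of a run $x^e$ consists of $e$ equally spaced copies of the expansion of $x$, without gaps, so it begins with an $e$-th power.
Thus $e\le\rho$. Next to each residue we store the minimum of the exponent and $2^k$, which can be maintained under addition in $O(k)$ time.
We try $k=2,4,8,\dots$ until all the above exponents $e$ are below $2^k-2$. Then all comparisons are correct, and $k=O(\log(\rho+1))$. This proves (b).
\end{proof}

\section{Seam queries}\label{sec:seam}

We now give the algorithm for Proposition~\ref{prop:seam}. It evaluates~\eqref{eq:step} over dyadic intervals of levels.
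For this it needs to recognize seams that will contain an unknown letter throughout an interval.

\subsection{Dictionaries}

Let $\F_a$ consist of $\varepsilon$ and all substrings of length at most $\mu+2$ of the neighbourhoods $N_a(D)$, where $D$ is busy at level $a$ or $a<\wake(D)<a^+$.
A neighbourhood has $O(\Lambda)$ runs, so it has $O(\Lambda^3)$ distinct substrings of this length. They can be listed by testing its exponents
for equality with $1,\dots,\mu+2$. Each $D$ satisfies the second condition for $O(\log n)$ levels $a$. Hence
\begin{equation}\label{eq:dict}
\sum_a|\F_a|=\Os(n\log n).
\end{equation}
We keep the sets $\F_a$ in search trees and fill them as the construction proceeds. A busy rule contributes when level $a$ is constructed.
A sleeping rule $D$ contributes when it wakes up. Its seam query will compute $s_a(D)$ for all $a$ with $a<\wake(D)<a^+$, and the ends are found in the histories.

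\begin{lemma}\label{lem:descent}
Let $a<j$, and let $w$ be a nonempty substring of length at most $\mu+2$ of the level-$a$ expansion of $N_j(A)$.
Then $w$ occurs in $N_a(D)$ for a rule $D$ such that $D$ is busy at level $a$, or $a<\wake(D)\le j$, or $D=A$ and $A$ is asleep at level $j$.
\end{lemma}

\begin{proof}
Fix an occurrence of $w$ in $A_a$ within the span of $N_j(A)$. Descend from $A$ in the derivation tree as long as the occurrence lies within the
level-$a$ image of a child, and let $D$ be the node where this stops. Since $|w|\le\kappa$, the occurrence lies in $N_a(D)$.
At level $a$ the rule $D$ is busy or asleep, as otherwise $D_a$ would be empty or equal to the image of a child.

It remains to exclude that $D\ne A$ and $D$ is asleep at level $j$. By symmetry, suppose that $D$ lies in the subtree of the right child $C$ of $A$.
Let $B'$ be the left child of $D$. The string $B'_j$ is a substring of $C_j$ with more than $\kappa$ runs, whereas $N_j(A)$ includes only the first $\kappa$ runs of $C_j$.
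So the last letter of $B'_j$ comes after all letters of $N_j(A)$. By Lemma~\ref{lem:parse}(a), the occurrence of $w$ ends no later than $B'_a$.
It starts within $D_a$, so it lies within $B'_a$. This contradicts the choice of $D$.
\end{proof}

Let $A$ be asleep at level $j$. Its \emph{padded seam} $\hat s_j$ is $s_j$, extended by the last letter of $u_j$ if $u_j$ is a marker,
and by the first letter of $v_j$ if $v_j$ is a marker. The padding makes nearby seams coincide, which is used in Lemma~\ref{lem:rep}.
By~\eqref{eq:step}, $\hat s_a$ lies within the span of $s_j$ whenever $a<j\le\wake(A)$.
We call $A$ \emph{familiar} at a level $j<\wake(A)$ if $\hat s_j$ belongs to the final set $\F_j$.

\begin{lemma}\label{lem:familiar}
If $A$ is familiar at level $j$ and $a<j<a^+$, then $A$ is familiar at level $a$.
\end{lemma}

\begin{proof}
The string $\hat s_j$ is nonempty and occurs in some $N_j(A')$, where $A'$ is busy at level $j$ or $j<\wake(A')<j^+\le a^+$.
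Apply Lemma~\ref{lem:descent} to $A'$ and $w=\hat s_a$, if the latter is nonempty. In each of the three cases $D$ contributes to $\F_a$.
\end{proof}

\subsection{The recursion}

Let $A\to BC$ be asleep throughout a dyadic interval $I=[a,b)$ whose levels have been constructed.
Let $U$ and $V$ be the restrictions to $I$ of the right history of $B$ and the left history of $C$.
By~\eqref{eq:step}, $s_b$ depends only on $I$, $U$, $s_a$ and $V$. It is computed by the procedure $\Zip(I,U,s_a,V)$.
A seam query for $s_j(A)$ applies $\Zip$ to the dyadic intervals of $[0,j)$ in order.

All procedures are memoized. We first look up the arguments, represented by signatures, in a search tree, and we \emph{execute} the call only if they are new.
An execution of $\Zip$ has three cases.
\begin{enumerate}
\item If $b-a\le2$, we apply~\eqref{eq:step} directly.
\item Otherwise, if $\hat s_a$ is in the current set $\F_a$, we call $\Zip$ on the first half of $I$ and then on the second half. We say that the call \emph{splits}.
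\item Otherwise we compute $s_{a+1}$ and $s_{a+2}$ directly. By Lemma~\ref{lem:parse}(c) we find a letter $z_{a+2}$ of $s_{a+2}$
whose span covers $s_{a+1}$, and hence $\hat s_a$. We then treat the two sides of this letter separately, as follows.
\end{enumerate}

In case 3, no known letter of a level $j$ with $a<j<b$ has $\hat s_a$ in its level-$a$ expansion. Such a letter would occur in the neighbourhood of a busy rule.
By Lemma~\ref{lem:descent}, $\hat s_a$ would then occur in $N_a(D)$ for a rule $D$ that is busy at level $a$ or has $a<\wake(D)\le j<a^+$.
This rule has already contributed to $\F_a$, a contradiction.

Therefore $z_{a+2}$ is unknown and lies in a unique letter $z_{a+3}$ of $s_{a+3}$. Continuing in this way we get letters $z_j$ for $a+2\le j\le b$, which are unknown for $j<b$.
Write $s_j=g_jz_jh_j$. No marker contains an unknown letter, so
\begin{equation}\label{eq:sides}
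g_{j+1}=f_j(u_jg_j),\qquad z_{j+1}=\tail(u_jg_j)\;z_j\;\head(h_jv_j),\qquad h_{j+1}=f_j(h_jv_j).
\end{equation}
For a dyadic interval $J=[c,d)$, the procedure $\Right$ takes $J$, $h_c$ and the restriction of $V$ to $J$. It returns $h_d$ and the string
\[
\enc(\head(h_cv_c))\,\rangle\;\cdots\;\enc(\head(h_{d-1}v_{d-1}))\,\rangle ,
\]
which is the part of $\code(z_d)$ that follows $\code(z_c)$. It uses~\eqref{eq:sides} if $|J|=1$, and otherwise it calls itself on both halves of $J$ and concatenates the returned strings.
The procedure $\Left$ is symmetric. We split $[a+2,b)$ into $O(\log n)$ dyadic intervals and apply both procedures to them in order.
This yields $g_b$, $h_b$ and $\code(z_b)$, and so it yields $s_b$.

\begin{lemma}\label{lem:onesided}
If case 3 is executed $k$ times, then there are $\Os((k+n)\log n)$ calls of $\Left$ and $\Right$.
\end{lemma}

\begin{proof}
Case 3 makes $O(k\log n)$ such calls directly, and each executed call makes at most two more. So it suffices to count the distinct calls of $\Right$.

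Fix an execution of case 3. The length of $h_{j+1}$ is the number of markers that start in $h_j$, so $|h_{j+1}|\le\lceil|h_j|/2\rceil$ by~\eqref{eq:sparse}.
Thus $|h_j|$ changes $O(\log\mu)$ times. There are $\Os(\log n)$ intervals $J=[c,d)$ for which $d+2>b$ or $|h_j|$ is not constant on $[c..d+2]$.
On any other interval the constant length is $0$ or $1$.

If it is $0$, the call is determined by $J$ and a restricted history. Over all executions of case 3 there are at most $\sum_J\nu_J=\Os(n\log n)$ such calls.

If it is $1$, then for $j\in[c..d+1]$ a marker starts at the letter $h_j$, and $h_{j+1}$ is the return word $h_jv_j$.
So $h_{d+1}$ is a known letter, and it determines $h_c$ and $v_c,\dots,v_d$. By Lemma~\ref{lem:ends} it determines the call on $J$.
The number of such calls is at most $\sum_{J=[c,d)}|K_{d+1}|$, which is $\Os(n\log n)$ by Proposition~\ref{prop:levels}.
\end{proof}

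\section{Counting the calls that split}\label{sec:count}

It remains to show that few distinct calls of $\Zip$ split. Nothing in this section is computed by the algorithm.

For a dyadic interval $J=[c,d)$ let $\bar J=[c..d+1]$. If $d+1<\wake(A)$, the \emph{profile} of $A$ on $J$ consists of the string $\hat s_{d+1}$
and the location of $\hat s_c$ in its level-$c$ expansion.

We will use the following description of the seams of $A\to BC$ below a level $b\le\wake(A)$. Let $a<b$, let $E$ be the level-$a$ expansion of $s_b$, and write
$E=L\,s_a\,R$, where $L$ is a suffix of $B_a$ and $R$ is a prefix of $C_a$. Denote the images of these strings at level $j$ by $E_j$, $L_j$ and $R_j$.
By Lemma~\ref{lem:parse}(a) and~\eqref{eq:step},
\begin{equation}\label{eq:cut}
E_j=L_j\,s_j\,R_j\quad(a\le j\le b),\qquad u_j=\tail(L_j),\quad v_j=\head(R_j)\quad(a\le j<b).
\end{equation}
Moreover $L_{b-1}=u_{b-1}$, and each earlier $L_j$ is the expansion of $L_{j+1}$ glued to $u_j$. So $L$ is determined by the right history of $B$ on $[a,b)$.

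\begin{lemma}\label{lem:profile}
The profile of $A$ on $J=[c,d)$ determines whether $A$ is familiar at level $c$. It determines the arguments of $\Zip$ for $A$ and $J$ up to $16$ possibilities.
\end{lemma}

\begin{proof}
The profile determines $\hat s_c$. There are four ways to remove the padding at level $c$, and four at level $d+1$.
Given these choices, \eqref{eq:cut} yields $s_c$ and all $u_j,v_j$ with $j\in[c..d]$. By Lemma~\ref{lem:ends}, these determine both histories on $J$.
\end{proof}

For a dyadic interval $I=[a,b)$, let $\A_I$ be the set of rules that are familiar at level $b$.
The next lemma says that, within $I$, each of them follows one representative at the lower levels and another one at the higher levels.

\begin{lemma}\label{lem:rep}
There is a set $G_I\subseteq\A_I$ of size $\Os(\nu_I+|\F_b|\log n)$ with the following property. Each $A\in\A_I$ has $O(\log\mu)$ \emph{bad} levels such that,
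for every dyadic $J$ for which $\bar J\subseteq I$ contains no bad level, $A$ has the same profile on $J$ as some rule in $G_I$.
\end{lemma}

\begin{proof}
For $A\in\A_I$ define $E=Ls_aR$ as above, and put $\alpha=|L|$ and $\sigma=|s_a|$. Let $U$ be the right history on $I$ of the left child of $A$.
Since $\F_b$ is closed under substrings, we have $s_b\in\F_b$. So there are at most $|\F_b|$ distinct strings $E$.

Consider the trie of these strings. At each inner node, call one edge to a child with the most strings in its subtree \emph{heavy}, and the other edges \emph{light}.
Let $\omega\in[\alpha..|E|]$ be maximal such that the letters at positions $\alpha+1,\dots,\omega$ of $E$ follow heavy edges.
Then either $\omega=|E|$ or the next edge is light. A path from the root has at most $\log_2|\F_b|$ light edges, so $\omega$ takes $O(\log n)$ values for each $E$.

The set $G_I$ contains two kinds of representatives:
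\begin{itemize}
\item for each occurring pair $(U,\sigma)$, a rule with the largest $\omega$;
\item for each occurring triple $(s_b,\omega,\sigma)$, a rule with the largest $\alpha$.
\end{itemize}
As $\sigma\le\mu$, the size of $G_I$ is as claimed. Fix $A\in\A_I$, and let $A^-$ and $A^+$ be its representatives of the first and the second kind.
We mark their data by the same superscripts. Let $i$ be the first level in $[a+1..b]$ at which the span of $s_i$ in $E$ ends after position $\omega$,
and let $i=b+1$ if there is none. We declare the level $i-1$ bad.

\paragraph{Case 1: Levels below $i-1$.}
The rules $A$ and $A^-$ have the same $U$, and hence the same $L$. After $L$, the string $E^-$ follows heavy edges at least as far as $E$ does.
So $Y=E[1..\omega]$ is a common prefix of $E$ and $E^-$, and its image $Y_j$ is a common prefix of $E_j$ and $E^-_j$.

Let $a\le j<i-1$. The span of $s_{j+1}$ lies within $Y$, so $u_js_jv_j$ lies within $Y_j$. A letter of $Y_j$ belongs to $L_j$ if and only if its span ends
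at or before $\alpha$. It belongs to $R_j$ if and only if its span starts after $\alpha+\sigma$. The same criteria hold for $A^-$.
By~\eqref{eq:cut}, the strings $u_j$, $s_j$ and $v_j$, and therefore $\hat s_j$, occupy the same intervals of $Y_j$ for both rules.
Hence $A$ and $A^-$ have the same profile on $J$ whenever $\bar J\subseteq[a,i-1)$.

\paragraph{Case 2: Levels from $i$ on.}
Suppose that $i\le b$. The rules $A$ and $A^+$ have the same $E$, and $\alpha\le\alpha^+\le\omega$.
Let $x_j$ be the number of letters of $E_j$ whose span ends in $(\alpha,\alpha^+]$, and let $y_j$ be the number of those whose span starts in $(\alpha+\sigma,\alpha^++\sigma]$.
Then $L^+_j$ is $L_j$ extended by $x_j$ letters, and $R_j$ is $R^+_j$ extended by $y_j$ letters.

The last letter of $s_i$ ends after $\omega$. So the letters counted by $x_i$ lie in $s_i$, and $x_i\le\mu$.
The letters counted by $y_i$ lie in $R_i$, so they also end after $\omega$. At most $\mu$ of them start at or before $\omega$, by repeated application of
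Lemma~\ref{lem:parse}(b) to the factorization of $E$ at $\omega$. The others start in $(\omega,\omega+\sigma]$. Thus $y_i\le2\mu$.

Each letter counted by $x_{j+1}$ ends with a different marker, and the last letter of this marker is counted by $x_j$.
By~\eqref{eq:sparse} we get $x_{j+1}\le\lceil x_j/2\rceil$, and symmetrically $y_{j+1}\le\lceil y_j/2\rceil$.
We declare $j\in[i,b)$ bad if $(x_j,y_j)\ne(x_{j+1},y_{j+1})$. There are $O(\log\mu)$ such levels.

Let $j\in[i,b)$ not be bad, so that $x_j=x_{j+1}\le1$. If $x_j=0$, then $L_j=L^+_j$, and the padded seams of $A$ and $A^+$ start at the same letter.
If $x_j=x_{j+1}=1$, then $L^+_j=L_jz$ for a letter $z$, and a marker ends at $z$. So $u^+_j$ is a marker, and the padded seam of $A^+$ starts at $z$.
By~\eqref{eq:sparse}, no marker ends at the last letter of $L_j$. So $u_j$ is not a marker, and the padded seam of $A$ starts at $z$ as well.
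The same argument with $y_j$ shows that the two padded seams end at the same letter of $E_j$.
Hence $A$ and $A^+$ have the same profile on $J$ whenever $\bar J\subseteq[i,b)$ contains no bad level.

\medskip
An interval $\bar J\subseteq I$ that avoids $i-1$ falls under one of the two cases.
\end{proof}

Call a pair $(A,J)$ \emph{relevant} if the profile of $A$ on $J$ is defined and $A$ is familiar at the first level of $J$.

\begin{lemma}\label{lem:profiles}
The relevant pairs give rise to $\Os(n\log^5n)$ distinct combinations of an interval and a profile.
\end{lemma}

\begin{proof}
Let $I_0$ be the smallest dyadic interval containing $[0..n+2]$, and let $G_{I_0}$ be the set of all rules.
For the dyadic intervals $I\subsetneq I_0$ take $G_I$ from Lemma~\ref{lem:rep}. Each level is the right endpoint of $O(\log n)$ of them.
By~\eqref{eq:dict} and Proposition~\ref{prop:levels}, $\sum_I|G_I|=\Os(n\log^3n)$.

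For each $I=[a,b)$ and each $A\in G_I$ we \emph{select} some pairs. Let $\delta$ be the last level in $I$ at which $A$ is familiar. If there is none, we select nothing.
Split $[a,\delta)$ into dyadic intervals $I_1,\dots,I_k$ according to the binary expansion of $\delta-a$, so that $k=O(\log n)$.
The right endpoint $b'$ of each of them satisfies $b'=\delta$ or $b'<\delta<(b')^+$. By Lemma~\ref{lem:familiar}, $A\in\A_{I_h}$ for all $h\in[1..k]$.

Call a level special if it is $\delta$, or the right endpoint of some $I_h$, or a bad level of $A$ for some $I_h$.
We select the pairs $(A,J)$ with $J\subseteq I$ for which $\bar J$ contains a special level. There are $\Os(\log n)$ special levels, and so $\Os(\log^2n)$ such pairs.
Over all $I$ and $A\in G_I$ we select $\Os(n\log^5n)$ pairs.

We claim that if $A\in G_I$, $J\subseteq I$ and $(A,J)$ is relevant, then some selected pair $(A',J)$ has the same profile. For $I=I_0$ this is the lemma.
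We use induction on $|I|$, and we may assume that $(A,J)$ is not selected. Since the pair is relevant, $J$ starts at or before $\delta$.
Since $\bar J$ contains no special level, it lies within a single $I_h$ and avoids the bad levels of $A$ for $I_h$.
By Lemma~\ref{lem:rep}, some $A'\in G_{I_h}$ has the same profile on $J$. The pair $(A',J)$ is relevant by Lemma~\ref{lem:profile}.
As $|I_h|<|I|$, the induction hypothesis applies to it.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:seam}]
Consider an executed call of $\Zip$ on $J=[c,d)$ that splits, made during a query for $A$. The dictionaries only grow, so $A$ is familiar at level $c$.
Either $(A,J)$ is relevant, or $d\in\{\wake(A)-1,\wake(A)\}$. The second option holds for $O(n\log n)$ pairs.
By Lemmas~\ref{lem:profile} and~\ref{lem:profiles}, $\Os(n\log^5n)$ executed calls split.

Every call of $\Zip$ is made by one of these calls or directly by a query. So there are $\Os(n\log^5n)$ calls of $\Zip$,
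and by Lemma~\ref{lem:onesided} there are $\Os(n\log^6n)$ calls of $\Left$ and $\Right$.
We charge each concatenation in case 3 to the call that returned the string. Then every call accounts for $\Lambda^{O(1)}$ evaluations of $\mk$,
search tree operations, and operations from Lemma~\ref{lem:msu}, which take $\Os(\log^2n)$ time.
The cost of filling the dictionaries is dominated by this. The total time is $\Os(n\log^8n)$.
\end{proof}

\end{document}
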